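# The Denjoy–Wolff theorem without compactness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D$ be the open unit ball of a complex space $L^p(\mu)$ of any dimension, $1<p<\infty$, and let $f$ be a fixed-point free holomorphic self-map of $D$. For $p\ne2$ we prove, with no further assumption on $f$, that the iterates $(f^n)$ converge in norm to a single boundary point. For $p=2$, where this is known to be false, we show that convergence can fail only if $f$ restricts to an automorphism of an infinite dimensional affine slice of $D$.

## 1. Introduction

The theorem of Denjoy and Wolff [10, 25] says that the iterates of a holomorphic self-map of the unit disc $\mathbb D$ without fixed point converge to one point of the unit circle $\mathbb T$. The same is true on Euclidean balls [16], on strongly convex domains [1] and on all bounded strictly convex domains in $\mathbb C^n$ [3].

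In infinite dimensions the subject has been shaped by a counterexample. Starting from an isometry of Edelstein [13], Stachura [24] constructed an automorphism $f$ of the Hilbert ball with $\liminf\|f^n(0)\|=0$ and $\limsup\|f^n(0)\|=1$. Positive results have therefore restricted the map. Convergence is known for compact maps of the Hilbert ball [8] and of strictly convex domains [18, 5], for condensing maps [19, 4], and for special classes such as averaged maps [23]. Compactness is also the standing hypothesis of Chu and Rigby [9], and of Chu [7], in their Denjoy–Wolff theorems for bounded symmetric domains. To our knowledge, no infinite dimensional Banach space has been known on whose ball the classical statement holds for all holomorphic maps.

In this paper we show that the $L^p$ spaces other than $L^2$ have this property. Theorem 6.1 states:

*If $1<p<\infty$ and $p\neq2$, the iterates of every fixed-point free holomorphic self-map of the open unit ball $D$ of $L^p(\mu)$ converge in norm to a boundary point, uniformly on $rD$ for each $r<1$.*

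The excluded case is the Hilbert ball, the bounded symmetric domain of rank one. There we show in Theorem 6.3 that automorphisms like Stachura's are the only obstruction. If the iterates do not converge, then $f$ acts as an automorphism on some infinite dimensional affine slice.

The difficulty is to exclude an orbit which approaches the boundary and yet keeps returning to a smaller ball. In Section 2 we turn such an orbit into one, in an ultrapower, which can be run backwards by a second holomorphic map. Section 3 collects estimates for complex geodesics. In Section 4 we introduce a holomorphic invariant of a pair of geodesics with a common end point. It is asymmetric when $p\ne2$, and this forces the orbit to spread out in infinitely many Euclidean directions at the boundary. In Section 5 we carry these directions back to one interior point, in the spirit of the Wong–Rosay theorem, and show that the tangent space there cannot contain them.

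We now fix notation. Throughout, $X$ is a uniformly convex complex Banach space with open unit ball $D$. The Kobayashi distance of $D$ is $\kappa$ and that of $\mathbb D$ is $\rho$, so $\kappa(0,x)=\tanh^{-1}\|x\|$. On $\kappa$-bounded sets, $\kappa$ is equivalent to the norm distance. A *disc* is a holomorphic map $\mathbb D\to D$, and a *geodesic* is an isometric disc. A holomorphic map into $\overline D$ with one value in $D$ takes all its values in $D$.

We use the following facts from [12] and [11, §§1–3]. The distance $\kappa$ equals the Carathéodory distance, and its balls are convex. For distinct $x,y\in D$ there is exactly one disc $\phi$ with $\phi(0)=x$ and $\phi(\tanh\kappa(x,y))=y$, and it is a geodesic. The vectors $\phi'(0)$, for discs with $\phi(0)=y$, form the closed unit ball of an equivalent norm $\|\cdot\|_y$ on $X$. We denote the resulting space by $X_y$ and the dual norm by $\|\cdot\|_y^*$. Derivatives of holomorphic self-maps are contractions for these norms, and a geodesic satisfies $\|\phi'(\lambda)\|_{\phi(\lambda)}=(1-|\lambda|^2)^{-1}$.

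## 2. Reversible orbits

We begin with a stable form of the uniqueness of geodesics.

**Lemma 2.1.** *Given $\theta\in(0,1)$ there is $\eta>0$ with the following property. Let $\phi,\psi$ be discs with $\phi(0)=\psi(0)=c$ and $\|c\|\le1-\theta$, and put $\chi=(\phi+\psi)/2$. If $\kappa(c,\chi(s))\ge\rho(0,s)-\eta$ for some $s\in[\theta,1)$, then $\|\phi(\lambda)-\psi(\lambda)\|\le\theta$ for $|\lambda|\le1-\theta$.*

*Proof.* Choose a holomorphic $g:D\to\mathbb D$ with $g(c)=0$ and $g(\chi(s))=\tanh\kappa(c,\chi(s))$. Write $g(\chi(\lambda))=\lambda k(\lambda)$, so that $|k|\le1$. For $\eta\le1$ the hypothesis gives $1-k(s)\le C\eta(1-s)/\theta$, and Harnack's inequality gives $1-\operatorname{Re}k(0)\le2C\eta/\theta$. Hence, for any given $t<1$, we have $\kappa(c,\chi(\lambda))\ge\rho(0,t)-1$ on $|\lambda|=t$ once $\eta$ is small. If $t$ is close enough to $1$, uniform convexity yields $\|\phi-\psi\|\le\theta$ on this circle, and therefore inside it. ∎

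The next result is essentially known (see [19, 21]). The first part uses asymptotic centres and the second uses an argument of Karlsson [20].

**Proposition 2.2.** *Let $f:D\to D$ be holomorphic and $x_n=f^n(0)$.*

*(i) If $(x_n)$ is $\kappa$-bounded, then $f$ has a fixed point.*

*(ii) Otherwise there is $\xi\in\partial D$ such that $f^n\to\xi$, uniformly on $\kappa$-bounded sets, along every subsequence for which $\|x_n\|\to1$.*

*Proof.* (i) Put $R(z)=\limsup\kappa(z,x_n)$ and $R_0=\inf R$. Suppose $R(z),R(z')<R_0+\eta$. If $R_0=0$, then $\kappa(z,z')<2\eta$. If $R_0>0$, put $s=\tanh(R_0+\eta)$. For large $n$ there are discs with value $x_n$ at $0$ and values $z,z'$ at $s$, and for some such $n$ we have $\kappa(x_n,(z+z')/2)>R_0-\eta$. So Lemma 2.1 applies. In both cases $\|z-z'\|\to0$ as $\eta\to0$. Thus $R$ has a unique minimum point, which is fixed because $R\circ f\le R$.

(ii) Put $(x|z)=\kappa(0,x)+\kappa(0,z)-\kappa(x,z)$. We claim that $\|x-z\|\ge\theta$ implies $(x|z)\le C(\theta)$. We may assume that $\|x\|$ and $\|z\|$ are close to $1$. On a shortest path from $x$ to $z$, choose $u$ with $\|u-x\|,\|u-z\|\ge\theta/2$. By uniform convexity, a norming functional $\ell$ of $x$ satisfies $\operatorname{Re}\ell(u)\le1-c(\theta)$. Hence
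$$\kappa(x,u)\ge\rho(\|x\|,\ell(u))\ge\kappa(0,x)-C(\theta).$$
The same holds for $z$, and the claim follows.

There are infinitely many $m$ with $\kappa(0,x_m)=\max_{n\le m}\kappa(0,x_n)$. For such $m$ and $n\le m$ we have $\kappa(x_n,x_m)\le\kappa(0,x_{m-n})\le\kappa(0,x_m)$. Therefore
$$(f^n(z)|x_m)\ge\kappa(0,x_n)-2\kappa(0,z)\qquad(z\in D).$$
By the claim these $x_m$ form a Cauchy sequence, and its limit $\xi$ has the stated property. ∎

A *reversible orbit* is a sequence $(y_n)_{n\in\mathbb Z}$ in $D$, together with holomorphic self-maps $F,G$ of $D$, such that $F(y_n)=y_{n+1}$ and $G(y_{n+1})=y_n$ for all $n$. We say that it *oscillates* if
$$\liminf_{n\to+\infty}\|y_n\|<\limsup_{n\to+\infty}\|y_n\|=1.$$

Let $M$ be the union of all reversible orbits of the pair $F,G$. It is closed in $D$, and $F,G$ restrict to mutually inverse isometries of $M$. By uniqueness of geodesics, $M$ contains the geodesic through any two of its points.

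**Proposition 2.3.** *Let $f:D\to D$ be holomorphic and fixed-point free, with $\liminf\|f^n(0)\|<1$. Then the open unit ball $\widehat D$ of an ultrapower $\widehat X\supset X$ contains an oscillating reversible orbit for which $F|_D=f$.*

*Proof.* Put $x_n=f^n(0)$. For large $R$ there is a free ultrafilter $\mathcal U$ containing $\{n:\kappa(0,x_n)\le R\}$. The ultrapower $\widehat X$ along $\mathcal U$ is uniformly convex, hence reflexive. The points of $\widehat D$ are the classes $[u_n]$ of $\kappa$-bounded sequences. For $j\in\mathbb Z$ and $x\in D$, define
$$F[u_n]=[f(u_n)],\qquad\Phi_j(x)=[f^{n+j}(x)],\qquad G[u_n]=\operatorname*{weak-lim}_{n\to\mathcal U}\Phi_{-n-1}(u_n).$$
By the Cauchy estimates these are well defined holomorphic maps into the closed unit ball of $\widehat X$ (cf. [11, §2]).

Since $\kappa(x_n,x_{n+j})\le\kappa(0,x_{|j|})$, the points $y_j=\Phi_j(0)$ lie in $\widehat D$. Clearly $F(y_j)=y_{j+1}$. Since $\Phi_j\circ f=\Phi_{j+1}$, we have $\Phi_{-n-1}(x_{n+j+1})=y_j$, and so $G(y_{j+1})=y_j$. In particular $F$ and $G$ map $\widehat D$ into itself.

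For $j\ge0$ we have $\kappa(x_{n+j},x_j)\le\kappa(x_n,0)$, whence $|\kappa(0,y_j)-\kappa(0,x_j)|\le R$. By Proposition 2.2(i) the orbit oscillates. ∎

We shall also need a coarse version of Całka's theorem [6]. It amounts to the fact that an infinite approximate subgroup of $\mathbb Z$ has bounded gaps (cf. [14]).

**Lemma 2.4.** *Let $\ell:\mathbb Z\to[0,\infty)$ be even, subadditive and unbounded, with $\liminf_{n\to\infty}\ell(n)<\infty$. For every $L$ there is an infinite set on which $\ell$ is bounded and whose distinct elements satisfy $\ell(n-m)>L$.*

*Proof.* Suppose this fails for $L$. Enlarging $L$, we may assume that $\Lambda=\{\ell\le L\}$ is infinite and contains $0$. A maximal subset of $\{\ell\le2L\}$ with the stated separation is finite. Hence $\Lambda+\Lambda\subset\Lambda+[-K,K]$ for some $K$. Fix $k\in\Lambda$ with $k>K$. For each $n\in\Lambda$, the set $\Lambda$ then meets $(n,n+k+K]$. So $\Lambda$ has bounded gaps and $\ell$ is bounded, a contradiction. ∎

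## 3. Complex geodesics in $L^p$

In Sections 3–5, $X=L^p(\mu)$ with $1<p<\infty$, and $q=p/(p-1)$. Our uses of Fubini's theorem involve only separable subspaces of $X$, so $\mu$ need not be $\sigma$-finite. Constants implied by $\lesssim$ and $\asymp$ depend only on $p$. We write
$$\langle x,x^*\rangle=\int xx^*\,d\mu,\qquad Jz=|z|^{p-2}\bar z,\qquad\epsilon(x)=1-\|x\|^p.$$
Put $\delta(z,z')=|z-z'|^2(|z|+|z'|)^{p-2}$ for complex numbers, and $\Delta(x,x')=\int\delta(x,x')\,d\mu$ for functions. We use the standard inequalities
$$|z'|^p-|z|^p-p\operatorname{Re}\big((z'-z)Jz\big)\asymp\delta(z,z')\asymp\big||z|^{p/2-1}z-|z'|^{p/2-1}z'\big|^2.\tag{3.1}$$
Thus $\delta$ and $\Delta$ satisfy the triangle inequality up to a constant factor. On bounded sets, $\Delta(x,x')\to0$ implies $\|x-x'\|\to0$.

We also have $|J(z+t)-Jz|\lesssim|t|(|z|+|t|)^{p-2}$, and the right side increases with $|t|$. It follows that
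$$|\langle x'-x,\,Jx''-Jx\rangle|\lesssim\Delta(x,x')+\Delta(x,x'').\tag{3.2}$$
Finally, for varying points $x,x'\in D$,
$$\Delta(x,x')+|\langle x'-x,Jx\rangle|=o(\epsilon(x))\quad\text{implies}\quad\kappa(x,x')\to0.\tag{3.3}$$
Indeed, for any fixed $R$, (3.1) shows that eventually $x+\lambda(x'-x)\in D$ for all $|\lambda|\le R$.

Call a geodesic $\gamma$ *centred* if the function $\lambda J\gamma(\lambda)$ on $\mathbb T$ is the boundary function of some $\tilde\gamma\in H^\infty(\mathbb D,L^q)$. The following description is known for $\ell^p$ [11, 17]. We include the duality argument, which goes back to Lempert [22] and to Royden and Wong.

**Lemma 3.1.** *Every geodesic becomes centred after composition with an automorphism of $\mathbb D$. A centred geodesic has the form*
$$\gamma(\lambda)=A\,b(\lambda)^r(1-\bar\alpha\lambda)^{2/p},\qquad\tilde\gamma(\lambda)=JA\;b(\lambda)^{1-r}(1-\bar\alpha\lambda)^{2/q},\qquad b(\lambda)=\frac{\lambda-\alpha}{1-\bar\alpha\lambda}.$$
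*Here $A\in L^p$, the measurable functions $\alpha$ and $r$ take values in $\overline{\mathbb D}$ and $\{0,1\}$, with $r=0$ where $|\alpha|=1$, and*
$$\int|A|^p\alpha\,d\mu=0,\qquad\int|A|^p(1+|\alpha|^2)\,d\mu=1.\tag{3.4}$$

*Proof.* Let $\phi$ be a geodesic, so $\|\phi\|=1$ a.e. on $\mathbb T$. The pairs $(\psi(0),\psi'(0))$, for $\psi$ in the closed unit ball of $H^\infty(\mathbb D,X)$, form a balanced convex set with nonempty interior. The pair given by $\phi$ lies on its boundary. Take a supporting functional there and extend it, with the same norm, from the $X$-valued disc algebra to $C(\mathbb T,X)$. By the F. and M. Riesz theorem and reflexivity, the extension has a density $\bar\lambda g$ with $0\ne g\in H^1(\mathbb D,L^q)$.

The functional attains its norm at $\phi$. Hence $\bar\lambda g=\varrho J\phi$ a.e., where $\varrho=\bar\lambda\langle\phi,g\rangle\ge0$. A nonnegative function in $\bar\lambda H^1$ is a multiple of $|1-\bar\alpha_0\lambda|^2$ with $|\alpha_0|\le1$, so we may take $\varrho=|1-\bar\alpha_0\lambda|^2$. In particular $g$ is bounded.

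The holomorphic function $\langle\phi-\phi(0),g\rangle/\lambda$ has positive real part, and modulus at most $2\varrho$ on $\mathbb T$. If $|\alpha_0|=1$, it would be $O((1-t)^2)$ at $t\alpha_0$, contrary to Harnack's inequality. So $m(\lambda)=(\lambda+\alpha_0)/(1+\bar\alpha_0\lambda)$ is an automorphism. The geodesic $\gamma=\phi\circ m$ is centred, with $\tilde\gamma=(g\circ m)(1-\bar\alpha_0m)^{-2}$.

Now let $\gamma$ be centred. At almost every point of the measure space, $\gamma$ and $\tilde\gamma$ are scalar functions in $H^p$ and $H^q$ with $\bar\lambda\gamma\tilde\gamma=|\gamma|^p\ge0$ on $\mathbb T$. Hence $|\gamma|^p=c|1-\bar\alpha\lambda|^2$ and $\gamma\tilde\gamma=c\,b\,(1-\bar\alpha\lambda)^2$. The first identity determines the outer factor of $\gamma$, and the second shows that its inner factor divides $b$. Equations (3.4) express that $\|\gamma\|=1$ on $\mathbb T$. ∎

For a centred geodesic $\gamma$ with $\gamma(1)=\xi$, let $S=\{\xi\ne0\}=\{A\ne0,\ \alpha\ne1\}$. Put $V=0$ off $S$, and on $S$ put
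$$V=\frac{\gamma'(1)}{\gamma(1)}=-\frac2p\,\frac{\bar\alpha}{1-\bar\alpha}+r\,\frac{1-|\alpha|^2}{|1-\alpha|^2},$$
the derivative being taken pointwise. By (3.4),
$$h:=\int V|\xi|^p\,d\mu=\int|A|^p\Big(\frac2p|\alpha|^2+r(1-|\alpha|^2)\Big)d\mu\in(0,2].$$

**Lemma 3.2.** *With constants depending only on $p$,*
$$\delta(\xi,\gamma(\lambda))\lesssim|A|^p|1-\lambda|^2,\qquad\langle\gamma(\lambda),J\xi\rangle=1-h(1-\lambda)+O(|1-\lambda|^2),\tag{3.5}$$
$$\frac{\epsilon(\gamma(\lambda))}{1-|\lambda|^2}\asymp h,\qquad\frac{\epsilon(\gamma(\lambda))}{1-|\lambda|^2}=\frac p2h+O(1-|\lambda|).\tag{3.6}$$

*Proof.* We show that $\delta(\xi,\gamma(\lambda))$ and $(\gamma(\lambda)-\xi)J\xi+(1-\lambda)V|\xi|^p$ are pointwise $O(|A|^p|1-\lambda|^2)$. Note that $|\xi|^p=|A|^p|1-\alpha|^2$ and $|V|\lesssim|1-\alpha|^{-1}$. Where $|1-\lambda|\le|1-\alpha|/2$, both bounds follow from
$$\gamma(\lambda)/\xi=1-(1-\lambda)V+O\big(|1-\lambda|^2|1-\alpha|^{-2}\big).$$
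Elsewhere they follow from $|\xi|+|\gamma(\lambda)|\lesssim|A||1-\lambda|^{2/p}$. This proves (3.5).

From (3.4) and $1-|b|^2=(1-|\lambda|^2)(1-|\alpha|^2)|1-\bar\alpha\lambda|^{-2}$ we obtain
$$\frac{\epsilon(\gamma(\lambda))}{1-|\lambda|^2}=\int|A|^p\Big(|\alpha|^2+r(1-|\alpha|^2)\frac{1-|b|^p}{1-|b|^2}\Big)d\mu.$$
The last quotient is comparable to $1$ and equals $p/2+O(1-|b|^2)$. Since $(1-|\alpha|^2)(1-|b|^2)\le4(1-|\lambda|^2)$, (3.6) follows. ∎

Rotations and uniform limits preserve the property of being centred. By (3.5) and the Cauchy estimates, the centred geodesics are equicontinuous on $\overline{\mathbb D}$.

**Lemma 3.3.** *Let $\phi_m$ be geodesics with $\phi_m(0)=c$ and $\phi_m(s_m)\to\xi\in\partial D$, where $0<s_m\le1$. Then $\phi_m$ converges uniformly on $\overline{\mathbb D}$. The limit is the only geodesic $\phi$ with $\phi(0)=c$ and $\phi(1)=\xi$.*

*Proof.* Write $\phi_m=\gamma_m\circ g_m$, where $\gamma_m$ is centred and $g_m$ is an automorphism fixing $1$. Since $\epsilon(c)\asymp h_m(1-|g_m(0)|^2)$, the $h_m$ are bounded below and the $g_m$ lie in a compact set of automorphisms. So the $\phi_m$ are equicontinuous. As $s_m\to1$, we have $\xi_m:=\phi_m(1)\to\xi$.

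For small $t>0$, put $x=(1-t)\xi_m$ and $x'=\phi_m\big(1-t/(h_mg_m'(1))\big)$. By (3.5), both $\Delta(x,x')$ and $\langle x'-x,Jx\rangle$ are $O(t^2)$. So (3.3) gives $\kappa(x,x')\to0$ as $t\to0$, uniformly in $m$.

Given $\eta>0$, we can thus fix $t$ so that $z=(1-t)\xi$ is within distance $\eta$ of $\phi_m([0,1))$ for all large $m$, and $s=\tanh\kappa(c,z)\ge1/2$. Then $\kappa(z,\phi_m(s))\le2\eta$, and the same holds for the midpoint of two such points $\phi_m(s)$. By Lemma 2.1 and equicontinuity, $(\phi_m)$ is uniformly Cauchy. Uniqueness follows by applying this to an alternating sequence. ∎

**Lemma 3.4.** *Let $\gamma$ be centred, let $R:D\to D$ be holomorphic with $R\circ\gamma=\gamma$, and let $s\in\mathbb D$. Then $T=R'(\gamma(s))$ fixes $\gamma'(s)$, and $T^*$ fixes $\tilde\gamma(s)$.*

*Proof.* The first assertion is clear. Put $y=\gamma(s)$ and $E=(\gamma-\gamma(0))/\lambda$. Then $\operatorname{Re}\langle E,\tilde\gamma\rangle\ge1-\|\gamma(0)\|$ on $\mathbb T$, hence on $\overline{\mathbb D}$. Given $x$ with $\langle x,\tilde\gamma(s)\rangle=0$, let
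$$W=x-\frac{\langle x,\tilde\gamma\rangle}{\langle E,\tilde\gamma\rangle}E.$$
Then $W(s)=x$, and $\langle W,J\gamma\rangle=0$ on $\mathbb T$. By (3.1), the map $\gamma+t(\lambda-s)W$ has supremum norm $1+o(|t|)$ as $t\to0$ in $\mathbb C$. Shrinking it towards $y$ by a factor $1-o(|t|)$ gives a disc, so
$$\|\gamma'(s)+tx\|_y\le\|\gamma'(s)\|_y+o(|t|).$$
Every norming functional $\varphi$ of $\gamma'(s)$ in $X_y$ therefore vanishes on $\ker\tilde\gamma(s)$. Hence $\varphi$ is unique and is a multiple of $\tilde\gamma(s)$. Since $T^*\varphi$ is also norming, $T^*\varphi=\varphi$. ∎

## 4. Geodesics with a common end point

Fix $\xi\in\partial D$. Let $S=\{\xi\ne0\}$ and let $\nu$ be the probability measure $|\xi|^p\mu$. To a centred geodesic $\gamma$ with $\gamma(1)=\xi$ we attach the *data*
$$v=V/h\in L^2(\nu),\qquad a=h^{-2/p}A\,1_{S^c}\in L^p(\mu).$$
Note that $\int v\,d\nu=1$. On $S$ we have $|1-\alpha||V|\asymp\max(|\alpha|,r)$. For $r=1$ this holds because $V=\frac1{1-\alpha}+(1-\frac2p)\frac{\bar\alpha}{1-\bar\alpha}$ and $|1-\frac2p|<1$. Consequently
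$$\|v\|_2^2+\|a\|^p\asymp1/h.\tag{4.1}$$

We pass to the half-plane $\operatorname{Re}w>0$ by setting
$$\Gamma(w)=\gamma\Big(\frac{2hw-1}{2hw+1}\Big),$$
and call $\Gamma$ a *geodesic at* $\xi$. From now on, constants in $O(\cdot)$ may depend on the geodesics. As $w\to\infty$, Lemmas 3.1 and 3.2 give, pointwise,
$$w\big(1-\Gamma(w)/\xi\big)\to v\ \text{ on }S,\qquad w^{2/p}\Gamma(w)\to a\ \text{ off }S,\qquad\delta(\xi,\Gamma(w))=O(|A|^p|w|^{-2}),\tag{4.2}$$
and also
$$\langle\Gamma(w),J\xi\rangle=1-w^{-1}+O(|w|^{-2}),\qquad\epsilon(\Gamma(w))\sim p\,|w|^{-2}\operatorname{Re}w.\tag{4.3}$$
These formulae show that the data depend only on the image of the geodesic.

For two geodesics at $\xi$, put $x=\Gamma_1(w)$ and $x'=\Gamma_2(w)$. Using (3.2), we obtain
$$\Delta(x,x')+|\langle x'-x,Jx\rangle|=O(|w|^{-2}).\tag{4.4}$$
By (3.3), it follows that $\kappa(\Gamma_1(t),\Gamma_2(t))\to0$ as $t\to+\infty$.

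Our invariant comes from a scalar interpolation problem. For $0<s<1$, let
$$N_s(z,z')=\min\{\|u\|_{H^p}^p:u(0)=z,\ u(s)=z'\}-|z|^p.$$
The minimum is the $p$-th power of a norm on $\mathbb C^2$ and is continuous in $s$. By uniform convexity, the extremal function depends continuously on $(z,z')$. An affine competitor and (3.1) give $0\le N_s\le C_s\delta$. Dividing out the prescribed zero gives
$$N_s(z,0)=(s^{-p}-1)|z|^p,\qquad N_s(0,z)=(s^{-p}-s^{2-p})|z|^p.\tag{4.5}$$

For $z$ near $1$ we have
$$N_s(1,z)=(s^{-2}-1)\,|z^{p/2}-1|^2.$$
To see this, let $k=1+c\lambda/(1-s\lambda)$, with $c$ chosen so that $k(s)=z^{p/2}$. This is a combination of the Szegő kernels at $0$ and $s$. Hence $J(k^{2/p})=\bar kk^{1-2/p}$ annihilates the functions in $H^p$ vanishing at these two points. So $k^{2/p}$ is extremal, and the formula follows.

For two geodesics at $\xi$, define
$$I_s(\Gamma_1,\Gamma_2)=\frac{p^2}4(s^{-2}-1)\|v_1-v_2\|_2^2+\int N_s(a_1,a_2)\,d\mu.$$
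By (4.2) and dominated convergence,
$$|w|^2\int N_s(\Gamma_1(w),\Gamma_2(w'))\,d\mu\to I_s(\Gamma_1,\Gamma_2),\qquad|w|^2\Delta(\Gamma_2(w),\Gamma_2(w'))\to0\tag{4.6}$$
whenever $w\to\infty$ and $w'/w\to1$.

**Lemma 4.1.** *Let $\Gamma_j,\Gamma_j^*$ $(j=1,2)$ be geodesics at $\xi$. Let $F:D\to D$ be holomorphic with $F(\Gamma_j(w))=\Gamma_j^*(w+it_j)$ for some real $t_j$. Then $I_s(\Gamma_1^*,\Gamma_2^*)\le I_s(\Gamma_1,\Gamma_2)$.*

*Proof.* Fix $\sigma$ with $p\sigma>I_s(\Gamma_1,\Gamma_2)$. Put $w=\sigma+i\tau$ with $\tau\to+\infty$, and let $x=\Gamma_1(w)$ and $x'=\Gamma_2(w)$.

We first construct a disc from $x$ to a multiple of $x'$. Let $u\in H^p(\mathbb D,L^p)$ be the pointwise extremal function with $u(0)=x$ and $u(s)=x'$. Put $\ell=p\langle u-x,Jx\rangle$, and let $H$ be the Herglotz integral of the nonnegative function $\|u\|^p-\|x\|^p-\operatorname{Re}\ell$ on $\mathbb T$. By (4.3) and (4.6),
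$$H(0)=\int N_s(x,x')\,d\mu<\epsilon(x)$$
for large $\tau$. By subharmonicity, on $\mathbb D$,
$$\|u\|^p\le\|x\|^p+\operatorname{Re}(\ell+H)\le\exp\big(\operatorname{Re}(\ell+H)-\epsilon(x)\big).$$
Hence $\phi=u\exp\big((H(0)-\ell-H)/p\big)$ is a disc with $\phi(0)=x$. The point $y=\phi(s)$ satisfies $\kappa(x,y)\le\rho(0,s)$. By (4.4) and the bound $|H(s)|\le\frac{1+s}{1-s}H(0)$, we have $y=(1+O(\tau^{-2}))\,x'$.

Next we find a point of $\Gamma_2$ near $y$. Since $\kappa(x,y)$ is bounded, $\sigma'=\tau^2\epsilon(y)/p$ stays in a compact subset of $(0,\infty)$. Let $w'=\sigma'+i\tau'$ with $|\tau'-\tau|\le\sqrt\tau$, and put $y'=\Gamma_2(w')$. Both $\Delta(y,y')$ and $\epsilon(y')-\epsilon(y)$ are $o(\tau^{-2})$. By (3.1), so is $\operatorname{Re}\langle y'-y,Jy\rangle$. By (3.2) and (4.3),
$$\operatorname{Im}\langle y'-y,Jy\rangle=1/\tau'-1/\tau+O(\tau^{-2}).$$
This changes sign in the allowed range of $\tau'$, so we can choose $\tau'$ to make it vanish. Then $\kappa(y,y')\to0$ by (3.3).

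Let $s<s'<1$. For large $\tau$ there is now a disc taking the values $F(x)$ at $0$ and $F(y')$ at $s'$. Integrating the $p$-th power of its norm over $\mathbb T$ gives
$$\int N_{s'}\big(\Gamma_1^*(w+it_1),\Gamma_2^*(w'+it_2)\big)\,d\mu\le\epsilon\big(\Gamma_1^*(w+it_1)\big).$$
Multiplying by $\tau^2$ and passing to the limit, we obtain $I_{s'}(\Gamma_1^*,\Gamma_2^*)\le p\sigma$. Let $s'\downarrow s$ and $p\sigma\downarrow I_s(\Gamma_1,\Gamma_2)$. ∎

Suppose now that $(y_n)$ is an oscillating reversible orbit. Let $\xi$ be the point given by Proposition 2.2(ii) for $F$. Let $\Gamma_n$ be a geodesic at $\xi$ through $y_n$, with data $(v_n,a_n)$ and constant $h_n$.

**Proposition 4.2.** *Let $p\ne2$. Then $\sup_n\|a_n\|<\infty$. For every $L$, the set $\{v_n\}$ contains an infinite bounded subset of $L^2(\nu)$ whose points are at mutual distance at least $L$.*

*Proof.* Let $m\to+\infty$ with $\|y_m\|\to1$, so that $y_m$ and $y_{m+1}$ tend to $\xi$. The map $F$ carries the geodesic from $y_n$ to $y_m$ onto the geodesic from $y_{n+1}$ to $y_{m+1}$, and $G$ carries it back. By Lemma 3.3,
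$$F(\Gamma_n(w))=\Gamma_{n+1}(c_nw+it_n)\qquad(c_n>0,\ t_n\in\mathbb R),$$
and $G$ inverts this. Since $\kappa(\Gamma_n(t),\Gamma_k(t))\to0$ as $t\to+\infty$ for all $n,k$, the $c_n$ have a common value $c$.

Write $y_n=\Gamma_n(w_n)$, so that $\operatorname{Re}w_n=c^n\operatorname{Re}w_0$. Along a $\kappa$-bounded subsequence of $(y_n)$, (3.6) shows that $h_n$ is bounded below and that $w_n$ stays in a compact subset of the half-plane. Hence $c=1$.

Fix $s\in(0,1)$. By Lemma 4.1, applied to $F$ and to $G$, the number $I(n,k)=I_s(\Gamma_n,\Gamma_k)$ depends only on $n-k$. The terms involving $v$ cancel in $I(n,0)-I(0,n)$. By (4.5) and the triangle inequality for the interpolation norm,
$$I(n,0)-I(0,n)=(s^{2-p}-1)\|a_n\|^p+O(1+\|a_n\|^{p-1}),$$
uniformly in $n$. The left side is odd in $n$. Adding the identities for $n$ and $-n$ gives
$$(s^{2-p}-1)\big(\|a_n\|^p+\|a_{-n}\|^p\big)=O\big(1+\|a_n\|^{p-1}+\|a_{-n}\|^{p-1}\big).$$
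As $p\ne2$, the sequence $(a_n)$ is bounded.

It follows that $\|v_{n+j}-v_n\|_2^2=\|v_j-v_0\|_2^2+O(1)$, uniformly in $n$ and $j$. So the even subadditive function $\ell(j)=\sup_n\|v_{n+j}-v_n\|_2$ differs from each $\|v_{n+j}-v_n\|_2$ by at most a fixed constant. By (4.1), it is bounded along a $\kappa$-bounded subsequence of $(y_n)$. If $\ell$ is unbounded, Lemma 2.4 completes the proof.

Suppose that $\ell$ is bounded. By (4.1) the $h_n$ are bounded below, so the points $\Gamma_n(1)$ form a $\kappa$-bounded set. Choose real numbers $\tau_n$ with $\tau_{n+1}-\tau_n=t_n$. For $j\ge0$ we have $F^j(\Gamma_n(1))=\Gamma_{n+j}(1+i(\tau_{n+j}-\tau_n))$. Therefore
$$\kappa(y_0,y_j)=\log(1+|\tau_{n+j}-\tau_n|)+O(1),$$
uniformly in $n$ and $j$. Lemma 2.4, applied to $j\mapsto\kappa(y_0,y_j)$, now gives a bounded infinite set of numbers $\tau_n$ at mutual distance at least $1$. This is impossible. ∎

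## 5. Euclidean subspaces of the tangent spaces

We need the infinitesimal form of $N_s$, namely
$$N(z,t)=\min\{\|u\|_{H^p}^p:u(0)=z,\ u'(0)=t\}-|z|^p.$$
It depends only on $|z|$ and $|t|$, and the minimum is again the $p$-th power of a norm. The competitor $z+t\lambda$, the Fejér mean $z+t\lambda/2$ and (3.1) show that
$$N(z,t)\asymp|t|^2(|z|+|t|)^{p-2}.\tag{5.1}$$

For $y\in D$ put $\Psi_y(x)=\int N(y,x)\,d\mu$. Integration over $\mathbb T$ shows that
$$\|x\|_y\le1\quad\text{implies}\quad\Psi_y(x)\le\epsilon(y).\tag{5.2}$$
Conversely,
$$\Psi_y(x)\le\epsilon(y)\quad\text{implies}\quad\|x-cy\|_y\le1\ \text{ for some }c\in\mathbb C.\tag{5.3}$$
Indeed, let $u$ be the pointwise extremal function and $H$ the Herglotz integral of $\|u\|^p$. Then $H(0)\le1$ and $\|u\|^p\le e^{\operatorname{Re}H-1}$, so $u\exp((H(0)-H)/p)$ is a suitable disc.

For $p\ne2$, the space $L^p$ has no contractively complemented Euclidean plane [2]. The spaces $X_y$ can have such subspaces (see Lemma 5.2), but the next lemma bounds their dimension in a stable way.

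**Lemma 5.1.** *Let $p\ne2$ and $y\in D$. There are $\eta>0$ and $d\in\mathbb N$ such that $|\operatorname{tr}QP|\le(1-\eta)d$ for all linear contractions $P:\ell_2^d\to X_y$ and $Q:X_y\to\ell_2^d$.*

*Proof.* Otherwise there are such contractions with $d\to\infty$ and $|\operatorname{tr}QP|/d\to1$. Composing $Q$ with the orthogonal projection onto $(Qy)^\perp$ changes the trace by at most $1$, so we may assume $Qy=0$. By (5.3) and convexity,
$$\|Qx\|\le\max\{1,\Psi_y(x)/\epsilon(y)\}\qquad(x\in X).\tag{5.4}$$

Let $\zeta$ be an isotropic complex Gaussian vector in $\ell_2^d$ with $\mathbb E\|\zeta\|^2=1$. Put $x=P\zeta$, and let $\varphi\in L^q$ represent the functional $(Q\,\cdot\,,\zeta)$. On the measure space define
$$\sigma=(\mathbb E|x|^2)^{1/2},\qquad\sigma_*=(\mathbb E|\varphi|^2)^{1/2},\qquad\beta=\mathbb E(x\varphi).$$
Then $\int\beta\,d\mu=\operatorname{tr}(QP)/d$ and $|\beta|\le\sigma\sigma_*$. Moreover $\|\sigma_*\|_q^q\asymp\mathbb E\|\varphi\|_q^q$ is bounded independently of $d$. By Hölder's inequality we can fix $\theta>0$, independent of $d$, so that the integral of $|\beta|$ off $\Omega=\{\sigma>\theta|y|\}$ is at most $1/2$.

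Let $g$ be a standard complex Gaussian variable. Fix $z\ge0$ and put $n(t)=N(z,t)$. This is a convex function of $t\ge0$. By (5.1) and $p\ne2$, the quotient $n'(t)/t$ is not a.e. constant. So there is a real $k\in C_c^\infty(0,\infty)$ with
$$\mathbb E\big(n'(|g|)k(|g|)\big)<0<\mathbb E\big(|g|k(|g|)\big).$$
For small $\tau>0$, the Lipschitz function $\psi(g)=g+\tau k(|g|)g/|g|$ satisfies, for some $\eta_0>0$,
$$\mathbb EN(z,\psi(g))<\mathbb EN(z,g),\qquad\mathbb E(\psi(g)\bar g)>1+\eta_0.$$
The first inequality persists for nearby $z$. By compactness, finitely many functions $\psi$ and a single $\eta_0$ serve all $z\in[0,1/\theta]$.

Choose a unimodular function $e$ with $e\beta=|\beta|$. Put $x'=ex$ off $\Omega$. On $\Omega$ put $x'=e\sigma\psi(x/\sigma)$, where $\psi$ is chosen measurably to serve $z=|y|/\sigma$. At each point of $\Omega$, the variable $g=x/\sigma$ is standard Gaussian, and $\varphi-(\beta/\sigma)\bar g$ is centred and independent of $g$. Hence
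$$\mathbb E(Qx',\zeta)=\int\mathbb E(x'\varphi)\,d\mu\ge\int|\beta|\,d\mu+\eta_0\int_\Omega|\beta|\,d\mu\ge1+\eta_0/2-o(1).\tag{5.5}$$

On the other hand, $Y=(\Psi_y+\|y\|^p)^{1/p}$ is a Lipschitz function on $L^p$. By (5.2) we have $Y(x/\|\zeta\|)\le1$, and all moments of $\|\zeta\|-1$ tend to $0$. Thus
$$\mathbb EY(x')^p\le\mathbb EY(x)^p\le1+o(1).$$
The map $\zeta\mapsto x'\in L^p$ has a Lipschitz constant independent of $d$, and $\zeta$ has covariance $d^{-1}I$. By Gaussian concentration, all moments of $(Y(x')-1)_+$ tend to $0$. Now (5.4) gives $|\mathbb E(Qx',\zeta)|\le1+o(1)$, contradicting (5.5). ∎

We next look at points near the boundary. Write $\|U\|_{2,y}^2=\int|U|^2|y|^p\,d\mu$.

**Lemma 5.2.** *Let $y\in D$ and $\epsilon=\epsilon(y)$.*

*(i) If $\int U|y|^p\,d\mu=0$ and $\sqrt\epsilon\,\|U\|_\infty\le\|U\|_{2,y}<\infty$, then*
$$\Big\|\frac{2\sqrt\epsilon}p\,yU\Big\|_y\le\|U\|_{2,y},\qquad\Big\|\frac p{2\sqrt\epsilon}\,\bar UJy\Big\|_y^*\le\|U\|_{2,y}.$$

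*(ii) If $p<2$, $E=yU+Z$ and $\langle E,Jy\rangle=0$, then $\epsilon^{1/2}\|E\|_y\lesssim\|U\|_{2,y}+\epsilon^{1/2-1/p}\|Z\|_p$.*

*(iii) If $p>2$ and $E=\bar UJy+Z$, then $\epsilon^{-1/2}\|E\|_y^*\lesssim\|U\|_{2,y}+\epsilon^{1/2-1/q}\|Z\|_q$.*

*Proof.* (i) We may assume $\|U\|_{2,y}^2=\epsilon$, so that $|U|\le1$. Then $\gamma=y(1+\lambda U)^{2/p}$ is a disc with $\gamma'(0)=\frac2pyU$, which gives the first bound. On $\mathbb T$ we have $\|\gamma\|=1$, and $\lambda J\gamma$ extends holomorphically to a map $\tilde\gamma$ with $\tilde\gamma(0)=\bar UJy$. For any disc $\phi$ with $\phi(0)=y$, the function $\langle\phi-\gamma,\tilde\gamma\rangle/\lambda$ has nonpositive real part. At $0$ this reads $\operatorname{Re}\langle\phi'(0),\bar UJy\rangle\le2\epsilon/p$, which is the second bound.

(ii) By (3.1), $\|y+\lambda E\|^p-\|y\|^p\lesssim|\lambda|^2\|U\|_{2,y}^2+|\lambda|^p\|Z\|_p^p$. So an affine disc gives the estimate.

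(iii) If $\|x\|_y\le1$, then $\int(|x|^2|y|^{p-2}+|x|^p)\,d\mu\lesssim\epsilon$ by (5.1) and (5.2). Apply the Cauchy–Schwarz and Hölder inequalities. ∎

Let $y_m\to\xi\in\partial D$, with $y_m\in D$, and put $\epsilon_m=\epsilon(y_m)$. Given $c\in D$, let $\gamma_m$ be a centred geodesic through $c$ and $y_m=\gamma_m(s_m)$, where $s_m\ge0$. Define
$$E_m=\frac{\gamma_m'(s_m)}{\langle\gamma_m'(s_m),Jy_m\rangle}\quad(p<2),\qquad E_m=\frac{s_m^{-1}\tilde\gamma_m(s_m)-Jy_m}{\epsilon_m}\quad(p>2).$$

**Lemma 5.3.** *Let $p\neq2$ and $p_0=\min(p,q)$. Let $(v,a)$ be the data of the geodesic at $\xi$ through $c$. Along a subsequence, $E_m$ is well defined and equals $y_mU_m+Z_m$ if $p<2$, or $\bar U_mJy_m+Z_m$ if $p>2$, where*
$$\epsilon_m^{1/2-1/p_0}\|Z_m\|_{p_0}\to0,\qquad\limsup_m\big\||y_m|^{p/2}U_m-|\xi|^{p/2}v\big\|_{L^2(\mu)}\lesssim\|a\|^{p/2}.$$

*Proof.* By Lemma 3.3 and its proof, $s_m\to1$ and a subsequence of $(\gamma_m)$ converges uniformly to a centred geodesic $\gamma$ through $c$ with $\gamma(1)=\xi$. Pass to a further subsequence for which $\gamma_m\to\gamma$ in $H^p$ at almost every point, $y_m\to\xi$ a.e., and $\sup_m|A_m|\in L^p$.

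Comparing the Fourier coefficients of $|\gamma_m|^p$ and $|\gamma|^p$ shows that $|A_m|\to|A|$, and that $\alpha_m\to\alpha$ where $A\ne0$. Where also $|\alpha|<1$, Hurwitz's theorem gives $r_m=r$ eventually. In particular $h_m\to h$, and (3.6) gives
$$(1-s_m^2)/\epsilon_m\to2/(ph).$$
We also have $|\gamma_m'(s_m)|\lesssim|A_m||1-\bar\alpha_ms_m|^{2/p-1}$. Hence $|\gamma_m'(s_m)Jy_m|\lesssim|A_m|^p|1-\bar\alpha_ms_m|$, and dominated convergence gives
$$\langle\gamma_m'(s_m),Jy_m\rangle\to h.$$

We now omit the index $m$ from $s,\alpha,r,y$, and write $b$ for $b_m(s_m)$. Let $\Omega_m=\{r=1,\ |b|<1/2\}$ and $Z_m=E_m1_{\Omega_m}$. On $\Omega_m$ we have $|1-\bar\alpha s|\lesssim1-s$. If $p<2$, use the bound on $\gamma_m'(s)$. If $p>2$, use $|\tilde\gamma_m(s)|+|Jy|\lesssim|A_m|^{p-1}|1-\bar\alpha s|^{2/q}$. In both cases $\|Z_m\|_{p_0}=O(\epsilon_m^{2/p_0-1})$, which proves the first assertion because $p_0<2$.

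Put $U_m=0$ on $\Omega_m\cup\{A_m=0\}$. Elsewhere $y\ne0$, and $U_m$ is determined by the identities
$$\frac{\gamma_m'(s)}y=-\frac2p\,\frac{\bar\alpha}{1-\bar\alpha s}+r\,\frac{1-|\alpha|^2}{b\,(1-\bar\alpha s)^2},$$
$$\frac1{1-s^2}\Big(\frac{\tilde\gamma_m(s)}{Jy}-s\Big)=-\frac\alpha{1-\alpha s}+r\,\frac{s-\alpha}{1-\alpha s}\cdot\frac{|b|^{-p}-1}{1-|b|^2}\cdot\frac{1-|\alpha|^2}{|1-\alpha s|^2},$$
in which the last terms are absent when $r=0$. Both right sides have modulus $\lesssim|1-\alpha s|^{-1}$. Almost every point of $S$ eventually lies outside $\Omega_m$, and there they converge to $V$ and $\frac p2\bar V$ respectively.

Thus $U_m\to v$ a.e. on $S$, and $|y_m|^p|U_m|^2\lesssim h^{-2}|A_m|^p$ for large $m$. The second assertion follows by dominated convergence, since $h^{-2}\int_{S^c}|A|^p\,d\mu=\|a\|^p$. ∎

**Theorem 5.4.** *If $p\ne2$, the open unit ball of $L^p(\mu)$ contains no oscillating reversible orbit.*

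*Proof.* Suppose that $(y_n)$ is one, and use the notation of Proposition 4.2. Put $K=1+\sup_n\|a_n\|^{p/2}$. Take $\eta$ and $d$ from Lemma 5.1 for the point $y_0$, and let $L$ be large.

By Proposition 4.2, the set $\{v_n\}$ contains a weakly convergent $L$-separated sequence. The normalised differences of its consecutive terms are weakly null and have $\nu$-mean zero. We can therefore find bounded orthonormal functions $W_1,\dots,W_d\in L^2(\nu)$ of mean zero, indices $n_j,k_j$ and numbers $L_j\ge L$ such that
$$\|W_j-(v_{n_j}-v_{k_j})/L_j\|_2\le1/L\qquad(j=1,\dots,d).$$
Extend each $W_j$ by zero off $S$.

Let $m\to+\infty$ along a sequence with $y_m\to\xi$, so that $|y_m|^p\to|\xi|^p$ in $L^1(\mu)$. Apply the Gram–Schmidt process to $1,W_1,\dots,W_d$ in $L^2(|y_m|^p\mu)$. This gives orthonormal functions $W_{j,m}$ of mean zero, which converge uniformly to $W_j$. For large $m$, Lemma 5.2(i) applies to every function in their span. Put
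$$x_j=\frac{2\sqrt{\epsilon_m}}p\,y_mW_{j,m},\qquad\varphi_j=\frac p{2\sqrt{\epsilon_m}}\,\overline{W_{j,m}}\,Jy_m.$$
Then $P\zeta=\sum_j\zeta_jx_j$ and $Qx=(\langle x,\varphi_j\rangle)_j$ are contractions $\ell_2^d\to X_{y_m}\to\ell_2^d$, and $QP$ is the identity.

The map $F^m\circ G^m$ fixes $M$ pointwise, and $G^m(y_m)=y_0$. Its derivative $T$ at $y_m$ therefore factors through $X_{y_0}$ by contractions. By Lemma 5.1,
$$|\operatorname{tr}QTP|\le(1-\eta)d.\tag{5.6}$$

Apply Lemma 5.3 to each of the points $c=y_{n_j}$ and $c=y_{k_j}$, and denote the corresponding elements $E_m$ by $E_j'$ and $E_j''$. All geodesics involved lie in $M$, so Lemma 3.4 applies to them.

If $p<2$, then $T$ fixes $E_j'-E_j''$, and this vector is annihilated by $Jy_m$. Lemmas 5.2(ii) and 5.3 give
$$\limsup_m\Big\|x_j-\frac{2\sqrt{\epsilon_m}}{pL_j}(E_j'-E_j'')\Big\|_{y_m}\lesssim K/L.$$
If $p>2$, then $T^*$ fixes $E_j'-E_j''$, because the terms $Jy_m$ cancel. Lemmas 5.2(iii) and 5.3 give
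$$\limsup_m\Big\|\varphi_j-\frac p{2\sqrt{\epsilon_m}\,L_j}(E_j'-E_j'')\Big\|_{y_m}^*\lesssim K/L.$$
In either case $\limsup_m|\langle Tx_j,\varphi_j\rangle-1|\lesssim K/L$ for every $j$. For $L$ large, this contradicts (5.6). ∎

## 6. Iteration of holomorphic maps

**Theorem 6.1.** *Let $D$ be the open unit ball of $L^p(\mu)$, where $\mu$ is any measure, $1<p<\infty$ and $p\ne2$. Let $f:D\to D$ be holomorphic and fixed-point free. Then there is $\xi\in\partial D$ such that*
$$\lim_{n\to\infty}\ \sup_{\|x\|\le r}\|f^n(x)-\xi\|=0\qquad(0\le r<1).$$

*Proof.* Every ultrapower of $L^p(\mu)$ is isometric to an $L^p$ space [15]. By Proposition 2.3 and Theorem 5.4, we have $\|f^n(0)\|\to1$. Now apply Proposition 2.2(ii). ∎

We turn to the ball $D$ of a Hilbert space $\mathcal H$. A *slice* is a nonempty intersection of $D$ with a closed complex affine subspace. On $\mathbb C\oplus\mathcal H$ consider the form $[(t,x),(t',x')]=t\bar t'-(x,x')$. A vector $z=(t,x)$ is *positive* if $[z,z]>0$. It then represents the point $x/t\in D$, which we also denote by $z$, and
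$$\cosh^2\kappa(z,z')=\frac{|[z,z']|^2}{[z,z][z',z']}.\tag{6.1}$$
Slices correspond to closed subspaces containing a positive vector. The Möbius transformations act transitively on $D$ and are induced by invertible operators preserving the form.

**Lemma 6.2.** *Let $g$ be a holomorphic self-map of a Hilbert ball. Suppose that $g(u_n)=u_{n+1}$ and $\kappa(u_{n+1},u_{k+1})=\kappa(u_n,u_k)$ for all $n,k\in\mathbb Z$. Then $g$ restricts to an automorphism of the smallest slice containing the $u_n$, induced by an invertible operator preserving the form.*

*Proof.* Compose $g$ on both sides with Möbius transformations which move $u_0$ and $u_1$ to $0$. We obtain a self-map $g_0$ with $g_0(0)=0$. Put $T=g_0'(0)$. For a unit vector $e$, the map $\lambda\mapsto g_0(\lambda e)/\lambda$ takes values in the closed ball, and is constant if it meets the sphere. Hence $\|g_0(x)\|=\|x\|$ if and only if $x\in\ker(I-T^*T)$, and in that case $g_0(x)=Tx$. So $g_0$ is a linear isometry on the ball of the closed span of the transformed points $u_n$. Transforming back, $g$ maps the smallest slice containing the $u_n$ onto the smallest slice containing the $u_{n+1}$, in the manner stated. These two slices coincide. ∎

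**Theorem 6.3.** *Let $f$ be a fixed-point free holomorphic self-map of a Hilbert ball $D$. Exactly one of the following holds.*

*(i) The iterates $f^n$ converge in norm to a point of $\partial D$, uniformly on $rD$ for each $r<1$.*

*(ii) The map $f$ restricts to an automorphism of an infinite dimensional slice, whose orbits satisfy $\liminf\|f^n(x)\|<\limsup\|f^n(x)\|=1$.*

*Proof.* The alternatives exclude each other. Suppose (i) fails. By Proposition 2.2, all orbits satisfy the inequality in (ii). Proposition 2.3 gives an oscillating reversible orbit $(y_n)$ in the ball of a Hilbert space $\widehat{\mathcal H}\supset\mathcal H$, with $F|_D=f$.

By Lemma 6.2, on the smallest slice containing this orbit, $F$ is induced by an invertible form-preserving operator $W$ on a closed subspace $\mathcal E\subset\mathbb C\oplus\widehat{\mathcal H}$. Represent $y_0$ by $y\in\mathcal E$ with $[y,y]=1$. A subsequence $W^{n_k}y$, with $n_k\to+\infty$, is bounded. We may assume that it converges weakly to some $y'\in\mathcal E$, and then $[y',y']\ge1$.

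Let $\Pi$ be the orthogonal projection onto $\mathbb C\oplus\mathcal H$. If $z$ is positive, so is $\Pi z$, and (6.1) gives
$$\cosh^2\kappa(u,z)=\cosh^2\kappa(u,\Pi z)\,\frac{[\Pi z,\Pi z]}{[z,z]}\qquad(u\in D).$$
For positive $z\in\mathcal E$ we have $\kappa(f(\Pi z),Wz)\le\kappa(\Pi z,z)$. Therefore
$$\cosh^2\kappa\big(f(\Pi z),\Pi Wz\big)\,[\Pi Wz,\Pi Wz]\le[\Pi z,\Pi z].\tag{6.2}$$
Hence the bounded Hermitian form
$$B(z,z')=[\Pi z,\Pi z']-[\Pi Wz,\Pi Wz']\qquad(z,z'\in\mathcal E)$$
is nonnegative on positive vectors. The series $\sum_{n\ge0}B(W^ny,W^ny)$ telescopes and converges.

Fix $j\in\mathbb Z$ and $e\in\mathcal E$, and put $z_k=W^{n_k+j}y$. These vectors are bounded and satisfy $[z_k,z_k]=1$. So $z_k+te$ is positive for all small complex $t$, uniformly in $k$. This gives
$$2|t|\,|B(z_k,e)|\le B(z_k,z_k)+|t|^2B(e,e).$$
Letting $k\to\infty$ and then $t\to0$, we obtain $B(W^jy',e)=0$.

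Put $u_j=\Pi W^jy'\in D$. By (6.2), $f(u_j)=u_{j+1}$ for all $j\in\mathbb Z$. By (6.1), $f$ preserves the distances between these points. Lemma 6.2 shows that $f$ is an automorphism of a slice containing them. Finally, Lemma 2.4 applied to $j\mapsto\kappa(u_0,u_j)$ shows that this slice contains a $\kappa$-bounded infinite separated set. So it is infinite dimensional. ∎

**Remark 6.4.** By Theorem 6.3, the Denjoy–Wolff theorem holds on the Hilbert ball whenever $f(D)$ contains no infinite dimensional slice. This includes the compact maps of [8]. It also holds whenever $\kappa(f(x),f(y))<\kappa(x,y)$ for all $x\ne y$.

**Example 6.5.** Theorem 6.1 depends on the norm itself, and not just on uniform convexity or the isomorphism class of the space. Suppose that $X$ has a contractive projection $\pi$ onto an isometric copy of $\ell^2$. Let $g$ be Stachura's automorphism of the ball of this copy. Then $g\circ\pi$ is a fixed-point free holomorphic self-map of $D$ whose iterates do not converge. This applies to the Schatten classes $S_p$, with $\pi$ the projection onto the first column. It also applies to $L^p[0,1]\oplus_p\ell^2$, which is uniformly convex and isomorphic to $L^p[0,1]$.
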